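\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\fl}{{\rm fl}}
\newcommand{\ov}{\overline}
\newcommand{\hc}{\widehat{c}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Imag}{\operatorname{Im}}

\begin{document}
\baselineskip=16pt

\title[Regulators of canonical extensions: a short proof]
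{Regulators of canonical extensions are torsion:\\ a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a simple normal crossings divisor in a smooth complex
quasi--projective variety $X$, and let $\rho$ be a representation of
$\pi_1(X-D)$ with unipotent monodromy around $D$. We give a short proof that
the extended Chern--Simons classes
$$
\hc_p(\rho/X)\in H^{2p-1}(X,\C/\Z)
$$
are rigid and torsion for $p\geq 2$. Iyer and Simpson proved this when $D$ has
at most two components, and for any number of components when $X$ is
projective. The present argument uses no monodromy weight filtrations, Rees
bundles, hermitian $K$--theory or variations of Hodge structure. It rests on
an elementary fact: allowing unipotent holonomy on each simplex does not change
the homology of the classifying space of the discrete group $GL_r(F)$, for a
subfield $F$ of $\C$.
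\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the result}

Let $X$ be a smooth connected quasi--projective variety over $\C$, let
$D\subset X$ be a divisor with simple normal crossings, and write $U:=X-D$.
We consider representations
$$
\rho:\pi_1(U)\longrightarrow GL_r(\C)
$$
whose monodromy around each component of $D$ is unipotent, and call them
\emph{unipotent along $D$}. Nothing is assumed at the boundary of $X$ itself.
We denote by $(E,\nabla)$ the flat bundle of $\rho$ and by $\ov E$ its
canonical extension to $X$ in the sense of Deligne \cite{De}.

\begin{theorem}\label{main}
There are canonical classes $\hc_p(\rho/X)\in H^{2p-1}(X,\C/\Z)$, $p\geq 1$,
with the following properties.
\begin{itemize}
\item[(a)] Their restrictions to $U$ are the Chern--Simons classes of
$(E,\nabla)$.
\item[(b)] The total classes satisfy
$\hc((\rho_1\oplus\rho_2)/X)=\hc(\rho_1/X)\cdot\hc(\rho_2/X)$ in the ring of
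differential characters.
\item[(c)] If $(X',D')$ is another such pair and $f:X'\to X$ is a morphism
with $f^{-1}(D)\subset D'$, then $\hc_p(f^*\rho/X')=f^*\hc_p(\rho/X)$.
\item[(d)] If $X$ is projective, $\hc_p(\rho/X)$ maps to the Deligne Chern
class $c_p^{\cD}(\ov E)\in H^{2p}_{\cD}(X,\Z(p))$.
\item[(e)] For $p\geq 2$, the class $\hc_p(\rho/X)$ is constant in continuous
families of representations unipotent along $D$.
\item[(f)] For $p\geq 2$, the class $\hc_p(\rho/X)$ is torsion. Hence so is
$c_p^{\cD}(\ov E)$ when $X$ is projective.
\end{itemize}
\end{theorem}

For $D=D_1\cup D_2$ this is \cite[Theorem 1.1]{IS2}, and we check in
\S\ref{comparison} that the classes are the same. As in
\cite[Proposition 4.7]{IS2}, rigidity is asserted for $p\geq2$ only, since
$\hc_1$ records $\det\rho$, which can move.

\subsection{Earlier proofs and the two difficulties}

Reznikov \cite{Re} proved torsion for flat bundles on projective varieties.
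Iyer and Simpson treated a smooth divisor in \cite{IS1}, two components in
\cite{IS2}, and any number of components, for $X$ projective, in \cite{IS3}.
All these proofs, and ours, follow Reznikov's plan: use rigidity to pass to a
number field, show that the imaginary parts of the classes vanish at every
embedding, and apply Borel's theorem. The divisor causes two difficulties.

\textbf{(A) The bundle $\ov E$ is not flat.}
Borel's theorem concerns the homology of a discrete group, and $\rho$ gives no
map from $X$ to its classifying space. In \cite{IS2} a map to a cubical model
of $BGL(F)^+$ is built from pairs of filtrations, using homotopy invariance of
$K$--theory. In \cite{IS3} the same purpose is served by weight filtrations,
a multi--Rees bundle, and Deligne cohomology of a cubical scheme.

We choose no filtrations on $X$. After triangulating $X$, the representation
attaches a matrix to each edge. These matrices fail to be a cocycle, but their
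holonomy on each simplex is unipotent. All such data form a complex $\cK(F)$,
and the inclusion $BGL_r(F)\subset\cK(F)$ is a homology isomorphism (Theorem
\ref{homology}). An explicit projector then shows that every period of
$\hc_p(\rho/X)$ is a period of a flat bundle (Proposition \ref{flatcycle}).
Rigidity follows, because flat bundles have only countably many periods.

\textbf{(B) The imaginary parts must vanish on $X$, and not just on $U$.}
Both \cite{IS2} and \cite{IS3} deform $\rho$ to a variation of Hodge structure
by \cite{Mo2}, and then carry the polarization across $D$. The first uses
self--dual splittings and hermitian $K$--theory, and the second uses posets of
isotropic filtrations.

We only rotate the Higgs field of a harmonic metric from $\theta$ to
$-\theta$. This joins $\rho$ to its conjugate dual, whose class is the complex
conjugate of $\hc_p(\rho/X)$. By rigidity the class is real.

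\subsection{Results used and sources of the ideas}

Beyond standard topology and Deligne's local description of $\ov E$, we quote
the following: the formalism of differential characters \cite{CS}, two
comparison theorems of Dupont--Hain--Zucker \cite{DHZ}, the existence of
harmonic metrics \cite{JZ,Mo}, Simpson's computation of their local monodromy
on curves \cite{Si1}, and Borel's theorem \cite{Bo,Bo2}. Each is stated where
it is needed. All of them also underlie the earlier proofs, directly or
through \cite{Mo2}. No result of \cite{IS1,IS2,IS3} enters the proof of
Theorem \ref{main}.

The connection of \S\ref{patched} is Deligne's patched connection, as used in
\cite{IS3}, and Lemma \ref{triangular} is a form of the invariance lemma for
nil--flat connections in \cite[\S4]{IS1}. Theorem \ref{homology} is a close
relative of the theorem of Clausen and {\O}rsnes Jansen
\cite[Theorem 1.3]{CJ} on the reductive Borel--Serre category, and of
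Volodin's model of $K$--theory \cite{Su}. Its two lemmas are of known type: a
contractible poset of filtrations also appears in \cite{IS3}, and Lemma
\ref{centre} goes back to Quillen \cite{Qu} and Nesterenko--Suslin \cite{NS}.
The projector of \S\ref{cycles} is a nilpotent version of a standard device
for almost flat bundles \cite{CGM,CD}. The circle action on harmonic bundles,
and its relation to the conjugate dual, come from the work of Hitchin and
Simpson; see \cite{Si2}.

\subsection{Outline}
\S\ref{characters} recalls differential characters. \S\ref{patched} defines
the classes and proves (a)--(d). \S\ref{complex} computes the homology of
$\cK(F)$, and \S\ref{cycles} deduces the reduction to flat bundles.
\S\ref{rigidity} proves rigidity and the vanishing of the imaginary parts.
\S\ref{proofmain} completes the proof, and \S\ref{comparison} identifies our
classes with those of \cite{IS2}.

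Homology has integer coefficients unless otherwise indicated, and groups are
discrete when we take their homology. The letter $T$ denotes the group of
upper triangular $r\times r$ matrices with diagonal entries $1$. A
\emph{unipotent subgroup} is a subgroup of a conjugate of $T$. A frame of a
bundle is viewed as an isomorphism from the trivial bundle $\C^r$, so matrices
act on frames on the right.

\section{Differential characters and triangular connections}
\label{characters}

Let $\nabla$ be a connection on a complex vector bundle over a manifold $M$,
with Chern forms $c_p(\nabla)$. The Cheeger--Simons character $\hc_p(\nabla)$
is a homomorphism from smooth $(2p-1)$--cycles to $\C/\Z$. It is compatible
with pullback and satisfies
\begin{equation}\label{stokes}
\hc_p(\nabla)(\partial w)=\int_w c_p(\nabla)\pmod\Z .
\end{equation}
These two properties characterize it; see \cite{CS} and \cite[\S3]{DHZ}. If
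$c_p(\nabla)=0$, the character belongs to
$\Hom(H_{2p-1}(M),\C/\Z)=H^{2p-1}(M,\C/\Z)$. In particular flat bundles define
a universal class
$$
\hc_p:H_{2p-1}(GL_r(\C))\longrightarrow\C/\Z .
$$
We use three standard facts. The first two are in \cite{CS}, and the third
follows from the characterization above.
\begin{itemize}
\item[(CS1)] The total character $\hc=1+\hc_1+\hc_2+\cdots$ takes direct sums
to products. The product of two classes in odd degree $\C/\Z$--cohomology has
image zero in $H^*(M,\C/\Q)$.
\item[(CS2)] For $p\geq2$, the class $\hc_p$ is constant in smooth families of
flat bundles.
\item[(CS3)] The character of the conjugate dual connection is
$\ov{\hc_p(\nabla)}$.
\end{itemize}

Call a connection \emph{triangular in a frame} if its connection matrix in
that frame is strictly upper triangular.

\begin{lemma}\label{triangular}
Let $\nabla_0,\nabla_1$ be connections on the same bundle. Suppose that near
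each point there is a frame in which both are triangular. Then their Chern
forms vanish and $\hc_p(\nabla_0)=\hc_p(\nabla_1)$ for all $p\geq1$.
\end{lemma}
\begin{proof}
The connection $(1-u)\nabla_0+u\nabla_1$ on $M\times[0,1]$ is triangular in
the same frames. Its curvature is then strictly upper triangular, so its Chern
forms vanish. Apply \eqref{stokes} to the product of a cycle with $[0,1]$.
\end{proof}

\section{The patched connection for $\rho$ unipotent along $D$}
\label{patched}

\subsection{Deligne frames}
A \emph{chart} is a coordinate polydisc $B\subset X$ in which
$D=\{z_1\cdots z_m=0\}$, with $m\geq0$. Let $v$ be a multivalued flat frame of
$E$ on $B-D$. A turn around $z_j=0$ changes $v$ into $v\exp(N_j)$, where
$N_1,\dots,N_m$ are commuting nilpotent matrices. The frame
$$
s:=v\,\exp\Big(-\sum_j\frac{\log z_j}{2\pi i}\,N_j\Big)
$$
is single valued, and by the definition of $\ov E$ it extends to a holomorphic
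frame of $\ov E|_B$. We call $s$ the \emph{Deligne frame} attached to $v$.
Replacing $v$ by $vk$, for a constant matrix $k$, replaces $s$ by $sk$. So we
can arrange that all the $N_j$ are strictly upper triangular, and we then call
$v$ \emph{triangular}. This can be done over any field of definition of
$\rho$. The branches of a triangular $v$ differ by elements of $T$.

\begin{lemma}\label{frames}
Let $f$ be as in Theorem \ref{main}(c), and let $B'\subset X'$ and
$B\subset X$ be charts with $f(B')\subset B$. Let $s$ be the Deligne frame of
a triangular $v$ on $B$, and let $s'$ be the Deligne frame of a multivalued
flat frame $v'$ of $f^*E$ on $B'-D'$. Choose $k\in GL_r(\C)$ such that $v'k$
agrees at some point with a branch of $f^*v$. Then
$$
s'k=(f^*s)\,h\qquad\text{for a holomorphic map } h:B'\to T .
$$
In particular $f^*\ov E$ is the canonical extension of $f^*E$.
\end{lemma}
\begin{proof}
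We may assume $k=1$ and $v'=f^*v$. The zeros of $f^*z_j$ lie in $D'$, so
$f^*z_j=\varepsilon_j\prod_l(z'_l)^{n_{jl}}$ with $\varepsilon_j$ invertible
on $B'$. The monodromy logarithms of $v'$ are therefore
$N'_l=\sum_jn_{jl}N_j$, which are nilpotent. The formula holds with
$h=\exp\big(\sum_j\frac{\log\varepsilon_j}{2\pi i}N_j\big)$, for suitable
branches of the $\log\varepsilon_j$.
\end{proof}

\subsection{Definition of the classes}
A cover $\{B_a\}$ of $X$ by charts is \emph{fine} if, for every $x\in X$, all
the $B_a$ containing $x$ lie in a single chart. Fine covers exist, since every
open cover of a paracompact space has a star refinement. A cover by charts
which refines a fine cover is fine.

Given a fine cover, choose a Deligne frame $s_a$ on each $B_a$, and let $d_a$
be the connection on $\ov E|_{B_a}$ for which $s_a$ is flat. With a partition
of unity $\{\zeta_a\}$ subordinate to the cover, put
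\begin{equation}\label{sharp}
\nabla^{\#}:=\sum_a\zeta_a\,d_a .
\end{equation}

\begin{proposition}\label{classes}
The Chern forms of $\nabla^{\#}$ vanish. The classes
$$
\hc_p(\rho/X):=\hc_p(\nabla^{\#})\in H^{2p-1}(X,\C/\Z)
$$
do not depend on the choices, and they satisfy (a)--(d) of Theorem
\ref{main}.
\end{proposition}
\begin{proof}
Let $f:X'\to X$ be as in (c). Let $\nabla'^{\#}=\sum\zeta'_bd'_b$ be formed
from a fine cover $\{B'_b\}$ of $X'$ which refines $\{f^{-1}(B_a)\}$. Given
$x'\in X'$, take a chart $B$ containing every $B_a$ through $f(x')$. It also
contains $f(B'_b)$ for every $B'_b$ through $x'$. Let $s$ be the Deligne frame
of a triangular $v$ on $B$. By Lemma \ref{frames}, each $f^*d_a$ and each
$d'_b$ which contributes near $x'$ has a matrix of the form $-dh\,h^{-1}$ in
the frame $f^*s$, where $h$ takes values in $T$. So $f^*\nabla^{\#}$ and
$\nabla'^{\#}$ are both triangular in this frame. By Lemma \ref{triangular}
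their Chern forms vanish and their classes agree.

Taking $f={\rm id}$ and a common refinement of two fine covers gives
independence of the choices. The general case gives (c). When $D$ is empty,
Deligne frames are flat and $\nabla^{\#}=\nabla$, so (a) is (c) for the
inclusion $(U,\emptyset)\to(X,D)$. The construction commutes with direct sums,
so (b) follows from (CS1).

For (d) we use \cite[Theorem 2]{DHZ} in the compact case. It says that if a
connection on a holomorphic bundle over a smooth projective variety has
$(0,1)$--part $\ov\partial$, then its character $\hc_p$ maps to the Deligne
Chern class of the bundle. (Here $\C/\Z$ is identified with $\C/\Z(p)$ through
$(2\pi i)^p$.) This applies to $\nabla^{\#}$ because the frames $s_a$ are
holomorphic.
\end{proof}

\section{The complex of unipotent holonomy}
\label{complex}

In this section $F$ is a subfield of $\C$, $G:=GL_r(F)$, and $T$ is taken over
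$F$.

\subsection{Definition and statement}
Let $S\subset\N$ be finite and nonempty. An \emph{edge system} on $S$ is a
family $g=(g_{ab})_{a,b\in S}$ in $G$ with $g_{aa}=1$ and
$g_{ba}=g_{ab}^{-1}$. We think of it as a local system on the complete graph
on $S$. Its \emph{holonomy group} at $a$ consists of the products
$g_{ab}g_{bc}\cdots g_{da}$. This group is unipotent if and only if
\begin{equation}\label{condition}
\text{there are $k_a\in G$ with }\ g_{ab}\in k_aTk_b^{-1}\ \text{ for all }a,b\in S .
\end{equation}
Indeed, if the holonomy at $c$ lies in $kTk^{-1}$ one takes $k_a=g_{ac}k$, and
the converse is clear.

\begin{definition}
The $\Delta$--complex $\cK(F)$ has as its $n$--simplices the pairs $(S,g)$,
where $S$ has $n+1$ elements and $g$ is an edge system on $S$ with unipotent
holonomy. Faces are obtained by deleting elements of $S$. The simplices with
trivial holonomy form a subcomplex $\cK^{\fl}(F)$.
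\end{definition}

The subcomplex $\cK^{\fl}(F)$ is Milnor's model of $BG$, and the $g_{ab}$ are
the transition matrices of the universal flat bundle on it.

\begin{theorem}\label{homology}
The inclusion $BG=\cK^{\fl}(F)\subset\cK(F)$ induces an isomorphism on
homology.
\end{theorem}

\subsection{Two lemmas on flags}
A \emph{flag} in a vector space $V$ is a set $W$ of subspaces
$0=W_0\subsetneq\dots\subsetneq W_q=V$. Flags are ordered by inclusion of
these sets, that is, by refinement. We say that $W$ is \emph{adapted} to a
group $\Gamma\subset GL(V)$ if $(\gamma-1)W_j\subset W_{j-1}$ for all
$\gamma\in\Gamma$ and all $j\geq1$. Any refinement of an adapted flag is
adapted.

\begin{lemma}\label{flags}
If $\Gamma\subset GL(V)$ is unipotent, the poset $\cF$ of flags adapted to
$\Gamma$ is contractible.
\end{lemma}
\begin{proof}
We use induction on $n=\dim V$. For $n\leq1$ the poset is a point. Otherwise
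choose a line $\ell$ fixed pointwise by $\Gamma$, and for $0\leq d\leq n$ put
\begin{align*}
\alpha_d(W)&:=\{A\in W:\dim A\leq d\}\cup\{A+\ell: A\in W,\ \dim A>d\},\\
\beta_d(W)&:=\{A\in W:\dim A\leq d\}\cup\{A+\ell: A\in W,\ \dim A\geq d\}.
\end{align*}
These are flags. They are adapted because
$(\gamma-1)(W_j+\ell)\subset W_{j-1}$. So $\alpha_d$ and $\beta_d$ are
order--preserving maps $\cF\to\cF$, and
$$
{\rm id}=\alpha_n\leq\beta_n\geq\alpha_{n-1}\leq\beta_{n-1}\geq\dots\geq\alpha_0\leq\beta_0 .
$$
Comparable maps of posets are homotopic, so the identity is homotopic to
$\beta_0$. The image of $\beta_0$ lies in the subposet of flags containing
$\ell$. This is the poset of adapted flags in $V/\ell$, which is contractible
by induction.
\end{proof}

\begin{lemma}\label{centre}
Let $W$ be a flag in $F^r$. Let $R\subset G$ be the group which preserves $W$
and acts trivially on $\Gr^W$, and let $P\subset G$ be the stabilizer of a
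refinement of $W$. Then $R$ is a normal subgroup of $P$, and
$H_*(P)\to H_*(P/R)$ is an isomorphism.
\end{lemma}
\begin{proof}
The first assertion is clear. Split $W$, and let $\psi$ act by $2^{-j}$ on the
$j$th summand. Then $\psi\in P$, and its image in $P/R$ is central. The groups
$R_i:=\{u\in R:(u-1)W_j\subset W_{j-i}\text{ for all }j\}$ form a central
series of $R=R_1$. Each $A_i:=R_i/R_{i+1}$ is a $\Q$--vector space on which
conjugation by $\psi$ is multiplication by $2^i$. So $\psi$ acts by $2^{ib}$
on $H_b(A_i)=\bigwedge^bA_i$.

Consider the $\Z[\psi]$--modules which are $\Q$--vector spaces and are killed
by a product of operators $\psi-2^c$ with $c\geq1$. This class is closed under
kernels, cokernels and extensions. The spectral sequences of the central
extensions,
$$
E^2_{a,b}=H_a(R/R_i)\otimes{\textstyle\bigwedge^b}A_i\ \Longrightarrow\ H_{a+b}(R/R_{i+1}),
$$
show by induction on $i$ that $H_n(R)$ belongs to the class for every $n>0$.
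Hence $\psi-1$ is invertible on $H_n(R)$. But a central element of a group
acts as the identity on the homology of that group with any coefficients.
Therefore $H_*(P/R,H_n(R))=0$ for $n>0$, and the Hochschild--Serre spectral
sequence gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{homology}}
A \emph{flag on a simplex} $\tau=(S,g)$ is a family of flags $(W(a))_{a\in S}$
in $F^r$ such that $g_{ab}W(b)=W(a)$ and each $W(a)$ is adapted to the
holonomy at $a$. It is determined by its value at one vertex. So the flags on
$\tau$ form a poset $\cF(\tau)$, contractible by Lemma \ref{flags}. They
restrict to flags on the faces of $\tau$.

Let $C_{m,n}$ be the free abelian group on the pairs consisting of an
$n$--simplex $\tau$ of $\cK(F)$ and a chain $W^0<\dots<W^m$ in $\cF(\tau)$.
Deleting flags and deleting vertices make this a double complex. Since each
$\cF(\tau)$ is contractible, the total complex computes $H_*(\cK(F))$. In the
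same way the subcomplex $C^{\fl}$, formed with the simplices of trivial
holonomy, computes $H_*(\cK^{\fl}(F))$. It therefore suffices to show that
$C^{\fl}_{m,\bullet}\to C_{m,\bullet}$ is a quasi--isomorphism for each $m$.

This map is a direct sum, over the $G$--orbits of chains of flags in $F^r$, of
maps induced by inclusions of $\Delta$--complexes $Z^{\fl}\subset Z$. Fix a
representative $W^0<\dots<W^m$ of an orbit. Let $P$ be its stabilizer, and let
$R$ be the group acting trivially on $\Gr^{W^0}$. We claim that
$Z^{\fl}\subset Z$ is a model for $BP\to B(P/R)$. By Lemma \ref{centre} this
will finish the proof.

For $Q=R$ or $Q=1$, let $Y_Q$ be the $\Delta$--complex whose simplices are the
triples $(S,g,y)$, where $g$ is an edge system on $S$ and
$y=(y_a)_{a\in S}$ satisfies
$$
y_a\in G/Q,\qquad g_{ab}\,y_b=y_a\quad\text{for all }a,b\in S .
$$
The group $P/Q$ acts freely on $Y_Q$ by right multiplication on the $y_a$.
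Given $g$, a coset $y_a=kQ$ extends to such a family $y$ exactly when the
holonomy at $a$ lies in $kQk^{-1}$, and the extension is unique. For $Q=R$
this condition says that $kW^0$ is adapted to the holonomy. For $Q=1$ it says
that the holonomy is trivial. Sending $y_a$ to the chain $y_aW^{\bullet}$ thus
gives
$$
Y_R/(P/R)=Z,\qquad Y_1/P=Z^{\fl}.
$$
The inclusion $Z^{\fl}\subset Z$ is induced by the equivariant map
$Y_1\to Y_R$.

It remains to see that $Y_Q$ is contractible. Given a finite subcomplex,
choose $c\in\N$ larger than all the labels occurring in it, and put
$y_c:=Q$. For each vertex $(a,y_a)$ of the subcomplex choose a representative
$g_{ac}$ of the coset $y_a$. These choices join every simplex of the
subcomplex to the vertex $(c,y_c)$, compatibly with faces. So the inclusion of
the subcomplex extends to its cone, and $Y_Q$ is contractible. \qed

\section{Reduction to cycles of flat bundles}
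\label{cycles}

\subsection{A projector}
Let $\cI$ be the manifold of idempotent matrices of rank $r$ and of a given
large size. The images of these matrices form a bundle on $\cI$, with the
connection $\nabla^{\cI}$ obtained by differentiating and then projecting.
This is compatible with enlarging the size by adding zeros. Each argument
below involves only a finite size, so we omit it from the notation.

Let $S\subset\N$ be finite and let $M$ be a manifold, possibly with corners.
Suppose we are given constants $k_a\in GL_r(\C)$ for $a\in S$, and smooth maps
$$
t:M\to\R^S-\{0\},\qquad g_{ab}:M\to k_aTk_b^{-1}.
$$
Define block matrices acting on $\bigoplus_{a\in S}\C^r$ by
\begin{equation}\label{projector}
e:=\Big(\frac{t_at_b}{|t|^2}\,g_{ab}\Big)_{a,b\in S},\qquad
\Phi(t,g):=1-(1-e^r)^r ,
\end{equation}
where $|t|$ is the Euclidean norm. The matrix $\Phi(t,g)$ does not involve the
$k_a$. It equals $e$ when $e$ is idempotent. Deleting an index $a$ with
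$t_a=0$ only removes rows and columns of zeros.

\begin{lemma}\label{idempotent}
$\Phi(t,g)$ is a smooth map $M\to\cI$, and the Chern forms of $\nabla^{\cI}$
pull back to zero under it.
\end{lemma}
\begin{proof}
Conjugating by the constant matrix ${\rm diag}(k_a)$, we may assume that all
$g_{ab}$ lie in $T$. Then $e$ preserves the constant subspaces
$V_j:=\C^S\otimes\C^j$, $0\leq j\leq r$. On each quotient
$V_j/V_{j-1}=\C^S$ it induces the orthogonal projector onto the line spanned
by the real unit vector $x:=t/|t|$. Hence $(e^2-e)^r=0$.

The polynomial $1-(1-\lambda^r)^r$ is congruent to $0$ modulo $\lambda^r$ and
to $1$ modulo $(\lambda-1)^r$. So $\Phi:=\Phi(t,g)$ is idempotent. It
preserves the $V_j$ and induces the same projectors as $e$ on the quotients,
so it has rank $r$. The connection $\Phi\circ d$ preserves the subbundles
$\Phi V_j$. On each successive quotient the section $x$ is flat, since
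$\sum x_a\,dx_a=0$. The curvature is therefore strictly triangular.
\end{proof}

On a simplex $(S,g)$ of $\cK(\C)$, take $t$ to be the barycentric coordinates.
By \eqref{condition} we obtain a smooth simplex $\Phi(t,g)$ in $\cI$, and this
construction commutes with faces. Evaluate $\hc_p(\nabla^{\cI})$ on the images
of cycles. By \eqref{stokes} and Lemma \ref{idempotent} the result vanishes on
boundaries, so it is a homomorphism
$$
\chi_p:H_{2p-1}(\cK(\C))\longrightarrow\C/\Z .
$$

\subsection{Comparison with a patched connection}
Let $M$ be a smoothly triangulated manifold whose vertices are labelled by
distinct elements of $\N$. Choose smooth functions $\phi_a\geq0$, supported in
the open stars of the vertices, with $\sum\phi_a^2=1$.

\begin{lemma}\label{compare}
Consider a bundle on $M$ with a frame $s_a$ on a neighborhood of the closed
star of each vertex $a$, and let $d_a$ be the connection for which $s_a$ is
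flat. Let constant matrices $g_{ab}=g_{ba}^{-1}$ be attached to the edges,
and put $g_{aa}=1$. Suppose that for each simplex, with vertex set $S$, there
are constants $k_a$ such that for all $a,b\in S$,
$$
g_{ab}\in k_aTk_b^{-1},\qquad
s_a^{-1}s_b\in k_aTk_b^{-1}\ \text{ on the simplex}.
$$
Then $g$ defines a map $\mu:M\to\cK(\C)$, and
$\mu^*\chi_p=\hc_p\big(\sum\phi_a^2d_a\big)$ on simplicial cycles.
\end{lemma}
\begin{proof}
The map $\mu$ is defined by \eqref{condition}. On the product of a simplex with
$[0,1]$, with $t$ the barycentric coordinates, put
$$
t^u:=(1-u)\,t+u\,\phi,\qquad g^u_{ab}:=(1-u)\,g_{ab}+u\,s_a^{-1}s_b .
$$
The vector $t^u$ is nonzero, and $g^u_{ab}\in k_aTk_b^{-1}$ because $T$ is
convex. Both $t_a$ and $\phi_a$ vanish on the face opposite to $a$, so the
maps $\Phi(t^u,g^u)$ agree on common faces. By Lemma \ref{idempotent} and
\eqref{stokes}, the character $\hc_p(\nabla^{\cI})$ has the same value on the
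images of a simplicial cycle at $u=0$ and at $u=1$. At $u=0$ this value is
that of $\mu^*\chi_p$.

For $u=1$, work on a relatively compact neighborhood of the cycle, where only
finitely many $\phi_a$ are nonzero. There $e=\iota\pi$, with
$$
\iota(w):=(\phi_as_a^{-1}w)_a,\qquad \pi\big((w_a)_a\big):=\sum_a\phi_as_aw_a .
$$
Since $\pi\iota=1$, the matrix $e$ is idempotent and $\iota$ identifies the
given bundle with its image. The pullback of $\nabla^{\cI}$ is
$$
\pi\circ d\circ\iota=\sum\phi_a^2d_a+\sum\phi_a\,d\phi_a=\sum\phi_a^2d_a .
\qedhere
$$
\end{proof}

Apply the lemma to a flat bundle, with flat frames $s_a$ and
$g_{ab}=s_a^{-1}s_b$. Then $\mu$ is the classifying map to $\cK^{\fl}(\C)$,
and $\sum\phi_a^2d_a$ is the flat connection. Every homology class of
$BGL_r(\C)$ comes from a manifold, for instance an open regular neighborhood
of a finite complex. Hence
\begin{equation}\label{restriction}
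\chi_p\ \text{ restricts on }\ \cK^{\fl}(\C)\ \text{ to the universal class }\ \hc_p .
\end{equation}

\subsection{The map $X\to\cK(F)$ attached to $\rho$}
Triangulate $X$ so finely that the closed star of each vertex $a$ lies in a
member $B_a$ of a fine cover. Choose a point $o_a\in B_a-D$ and a path to it
from the base point of $U$. For each edge $ab$ with $a<b$, choose a path in
$(B_a\cup B_b)-D$ between $o_a$ and $o_b$. These paths form loops
$\gamma_{ab}\in\pi_1(U)$, with $\gamma_{ba}=\gamma_{ab}^{-1}$. None of this
depends on $\rho$.

Suppose that $\rho$ takes values in $GL_r(F)$, with $F\subset\C$. Let $v_a$ be
the multivalued flat frame on $B_a-D$ obtained by continuing the standard
basis to $o_a$, and let $s_a$ be its Deligne frame. Put
$g_{ab}:=\rho(\gamma_{ab})$, the loops being oriented so that this is the
matrix of parallel transport from $o_b$ to $o_a$ in the frames $v_b$, $v_a$.

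Consider a simplex with vertex set $S$. The charts $B_a$, $a\in S$, all
contain the simplex, so they lie in one chart $B$. Choose a triangular frame
$v$ on $B-D$ defined over $F$. Choose $k_a\in GL_r(F)$ such that $v_ak_a$ is a
branch of $v$ at $o_a$. Parallel transport within $B-D$ takes branches of $v$
to branches of $v$, so $g_{ab}\in k_aTk_b^{-1}$. By Lemma \ref{frames} with
$f={\rm id}$, we also have $s_a^{-1}s_b\in k_aTk_b^{-1}$ on the simplex. Thus
$g$ defines a map $\mu_\rho:X\to\cK(F)$. Since $\sum\phi_a^2d_a$ is a
connection of the form \eqref{sharp}, Lemma \ref{compare} gives
\begin{equation}\label{pullback}
\hc_p(\rho/X)=\mu_\rho^*\,\chi_p .
\end{equation}

\begin{proposition}\label{flatcycle}
Let $\rho:\pi_1(U)\to GL_r(F)$ be unipotent along $D$, and let
$\eta\in H_{2p-1}(X)$. There is a class $\xi\in H_{2p-1}(GL_r(F))$ such that
$$
\big\langle\hc_p(\sigma\rho/X),\eta\big\rangle=\big\langle\hc_p,\sigma_*\xi\big\rangle
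$$
for every homomorphism $\sigma:GL_r(F)\to GL_r(\C)$ which takes unipotent
subgroups to unipotent subgroups.
\end{proposition}
\begin{proof}
By Theorem \ref{homology}, $\mu_{\rho*}\eta$ comes from a class $\xi$ on
$\cK^{\fl}(F)$. Applying $\sigma$ to edge systems gives a map
$\cK(F)\to\cK(\C)$ which preserves the flat subcomplexes, and
$\mu_{\sigma\rho}=\sigma\circ\mu_\rho$. Now use \eqref{pullback} for
$\sigma\rho$, together with \eqref{restriction}.
\end{proof}

We will apply this to the homomorphisms induced by field embeddings
$F\to\C$, and, for $F=\C$, to $\kappa(g):={}^t\ov g^{\,-1}$.

\section{Rigidity and vanishing of the volume regulators}
\label{rigidity}

The representations of rank $r$ which are unipotent along $D$ form the set
$\cR$ of complex points of an affine scheme of finite type over $\Q$. Recall
that a complex algebraic set has finitely many connected components, and that
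two points of one component are joined by a piecewise smooth path.

\begin{proposition}[Rigidity]\label{rigid}
For $p\geq2$, the class $\hc_p(\rho/X)$ depends only on the connected
component of $\rho$ in $\cR$.
\end{proposition}
\begin{proof}
The image $\Sigma\subset\C/\Z$ of the universal class $\hc_p$ is countable.
Indeed, each of its elements is the value of $\hc_p$ of a flat bundle of rank
$r$ on a homology class of a regular neighborhood $M$ of a finite complex.
There are countably many complexes and homology classes. By (CS2), the value
depends only on the component of the monodromy in
$\Hom(\pi_1(M),GL_r(\C))$.

Let $\rho_u$ be a smooth path in $\cR$ and let $\eta$ be a simplicial cycle in
$X$. By Proposition \ref{flatcycle} with $F=\C$, the function
$u\mapsto\langle\hc_p(\rho_u/X),\eta\rangle$ takes values in $\Sigma$. By
\eqref{pullback}, it is the value of $\hc_p(\nabla^{\cI})$ on the cycle
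obtained by substituting $g_{ab}=\rho_u(\gamma_{ab})$ in \eqref{projector}.
This cycle depends smoothly on $u$, so the function is continuous by
\eqref{stokes}. A continuous function from an interval to a countable subset
of $\C/\Z$ is constant.
\end{proof}

We now recall two results on harmonic bundles. A hermitian metric $h$ on a
flat bundle gives a decomposition $\nabla=\nabla^h+\theta+\theta^*$, where
$\nabla^h$ is unitary, $\theta$ has type $(1,0)$, and $\theta^*$ is its
adjoint. Let $\ov\partial_h$ be the $(0,1)$--part of $\nabla^h$. The metric is
\emph{pluriharmonic} if $(\ov\partial_h+\theta)^2=0$. In that case, for
$|\lambda|=1$, the connection
$$
\nabla_\lambda:=\nabla^h+\lambda\theta+\ov\lambda\theta^*
$$
is flat, and $h$ is pluriharmonic for it, with Higgs field $\lambda\theta$.
\begin{itemize}
\item[(H1)] \cite[Theorem 1.1]{Mo}, refining \cite{JZ}. A semisimple flat
bundle on the complement of a normal crossings divisor in a smooth projective
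variety has a pluriharmonic metric which is \emph{tame and pure imaginary}.
This means that the Higgs bundle extends with logarithmic poles, and that the
eigenvalues of the residues of $\theta$ lie in $i\R$.
\item[(H2)] \cite[table on p.~720]{Si1}. For a tame harmonic bundle on a
curve, the growth of $h$ at a puncture defines a parabolic extension of
$(E,\ov\partial_h)$, and $\theta$ has a residue on each graded piece. Let
$(\alpha,\nu)$ run through the pairs consisting of a parabolic weight
$\alpha\in[0,1)$ and an eigenvalue $\nu$ of the residue on $\Gr_\alpha$. The
eigenvalues of the local monodromy of $\nabla$ are the numbers
$\exp(-2\pi i\alpha+4\pi\Imag\nu)$.
\end{itemize}

\begin{proposition}\label{rotation}
Every $\rho\in\cR$ lies in the same connected component as $\kappa\rho$.
\end{proposition}
\begin{proof}
The semisimplification of $\rho$ is a limit of conjugates of $\rho$, so it
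lies in the same component of $\cR$. As $\kappa$ is a homeomorphism of $\cR$,
we may assume that $\rho$ is semisimple. Choose a smooth projective
compactification $\ov X$ of $X$ such that $\ov X-U$ has normal crossings, and
take $h$ as in (H1). After conjugating $\rho$, the standard basis at the base
point is orthonormal.

Let $\rho_\lambda$ be the monodromy of $\nabla_\lambda$ in this basis. It is
continuous in $\lambda$, and $\rho_1=\rho$. The identity
$$
d\,h(w,w')=h(\nabla_1w,w')+h(w,\nabla_{-1}w')
$$
shows that $\rho_{-1}=\kappa\rho$. It remains to check that
$\rho_\lambda\in\cR$.

Restrict to a general complete intersection curve in $\ov X$. It is transverse
to the boundary and meets every component of $D$. At a point of $D$ on this
curve, (H2) gives $\exp(-2\pi i\alpha+4\pi\Imag\nu)=1$ for all pairs
$(\alpha,\nu)$. Thus $\alpha=0$ and $\Imag\nu=0$. Since $\nu\in i\R$, we get
$\nu=0$. Replacing $\theta$ by $\lambda\theta$ changes neither
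$\ov\partial_h$ nor $h$, so it keeps $\alpha$ and multiplies $\nu$ by
$\lambda$. By (H2) again, the local monodromy of $\nabla_\lambda$ is
unipotent.
\end{proof}

\begin{corollary}\label{volume}
For every $\rho\in\cR$ and $p\geq2$, the volume regulator
$\Imag\hc_p(\rho/X)\in H^{2p-1}(X,\R)$ is zero.
\end{corollary}
\begin{proof}
Proposition \ref{flatcycle}, applied with $\sigma={\rm id}$ and
$\sigma=\kappa$, and (CS3) give
$\hc_p(\kappa\rho/X)=\ov{\hc_p(\rho/X)}$. By Propositions \ref{rigid} and
\ref{rotation}, the left side equals $\hc_p(\rho/X)$.
\end{proof}

\section{Proof of the main theorem}
\label{proofmain}

Borel's theorem \cite{Bo,Bo2} says that for a number field $F$ and $p\geq2$,
the regulator map
$$
K_{2p-1}(F)\otimes\Q\longrightarrow\prod_{\sigma:F\to\C}\R
$$
is injective. By \cite[Theorem 3]{DHZ}, its $\sigma$--component is, up to a
nonzero constant, the Hurewicz map followed by $\Imag\sigma^*\hc_p$. We use it
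in the following form.

\begin{lemma}\label{borel}
Let $F\subset\C$ be a number field, $p\geq2$, and
$\xi\in H_{2p-1}(GL_r(F))$. If $\Imag\langle\hc_p,\sigma_*\xi\rangle=0$ for
every embedding $\sigma:F\to\C$, then $\langle\hc_p,\xi\rangle\in\Q/\Z$.
\end{lemma}
\begin{proof}
Pass to $H_*(GL(F),\Q)$, which is a Hopf algebra under direct sum. By the
Milnor--Moore theorem \cite{MM} for $BGL(F)^+$, the image of $\xi$ is
$\xi'+\xi''$, where $\xi'\in K_{2p-1}(F)\otimes\Q$ and $\xi''$ is a sum of
products of classes of positive degree. By (CS1), each $\sigma^*\hc_p$ is
additive on direct sums modulo $\Q$. As a $\C/\Q$--valued class it therefore
vanishes on $\xi''$. So all the regulators of $\xi'$ vanish, and $\xi'=0$ by
Borel's theorem. Hence $\langle\hc_p,\xi\rangle=0$ in $\C/\Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{classes} gives the classes and (a)--(d), and Proposition
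\ref{rigid} gives (e). To prove (f), let $p\geq2$. Every component of $\cR$
contains a point defined over $\ov\Q$, so by (e) we may assume that $\rho$
takes values in $GL_r(F)$ for a number field $F$.

Let $\eta\in H_{2p-1}(X)$, and take $\xi$ as in Proposition \ref{flatcycle}.
For each embedding $\sigma:F\to\C$ the representation $\sigma\rho$ belongs to
$\cR$, so Corollary \ref{volume} gives
$$
\Imag\langle\hc_p,\sigma_*\xi\rangle=\Imag\langle\hc_p(\sigma\rho/X),\eta\rangle=0 .
$$
By Lemma \ref{borel},
$\langle\hc_p(\rho/X),\eta\rangle=\langle\hc_p,\xi\rangle$ lies in $\Q/\Z$.
Since $H_{2p-1}(X)$ is finitely generated, $\hc_p(\rho/X)$ is torsion. The
assertion about $c_p^{\cD}(\ov E)$ follows from (d).
\end{proof}

\section{Comparison with the bifiltered construction}
\label{comparison}

The classes of \cite{IS1,IS2} are the characters of a smooth connection
$\nabla'$ on $\ov E$ with the following property; see
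\cite[Theorem 4.3]{IS2}.
\begin{itemize}
\item[($*$)] Each point of $X$ has a neighborhood $O$ with a filtration of
$E|_{O-D}$ by flat subbundles whose graded pieces extend to flat bundles on
$O$. The connection $\nabla'$ preserves the canonical extension of this
filtration and induces these flat connections on the graded pieces.
\end{itemize}
Near $D_1\cap D_2$ the filtration is a lexicographic refinement of the pair of
filtrations used in \cite{IS2}.

\begin{proposition}
If $\nabla'$ satisfies {\rm($*$)}, then $\hc_p(\nabla')=\hc_p(\rho/X)$ for all
$p\geq1$. In particular, the classes of Theorem \ref{main} agree with those of
\cite{IS1} and \cite{IS2}.
\end{proposition}
\begin{proof}
Form $\nabla^{\#}$ from a star refinement of a cover by charts, each contained
in some $O$. For a given point, all the $B_a$ containing it then lie in a
chart $B\subset O$. Choose the multivalued flat frame $v$ on $B-D$ compatibly
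with the filtration. The local monodromy is trivial on the graded pieces, so
$v$ is triangular and its Deligne frame $s$ induces flat frames of the graded
pieces. Hence $\nabla'$ is triangular in the frame $s$. So is $\nabla^{\#}$
near the given point, by the proof of Proposition \ref{classes}. Lemma
\ref{triangular} gives the equality.
\end{proof}

\begin{thebibliography}{CGM}

\bibitem[Bo1]{Bo} A. Borel, \emph{Stable real cohomology of arithmetic
groups}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974), 235--272.

\bibitem[Bo2]{Bo2} A. Borel, \emph{Cohomologie de $SL_n$ et valeurs de
fonctions z\^eta aux points entiers}, Ann. Scuola Norm. Sup. Pisa (4)
\textbf{4} (1977), 613--636.

\bibitem[CD]{CD} J. R. Carri\'on and M. Dadarlat, \emph{Almost flat
$K$--theory of classifying spaces}, arXiv:1503.06170.

\bibitem[CS]{CS} J. Cheeger and J. Simons, \emph{Differential characters and
geometric invariants}, Lecture Notes in Math. \textbf{1167}, Springer, 1985,
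50--80.

\bibitem[CJ]{CJ} D. Clausen and M. {\O}rsnes Jansen, \emph{The reductive
Borel--Serre compactification as a model for unstable algebraic $K$--theory},
arXiv:2108.01924.

\bibitem[CGM]{CGM} A. Connes, M. Gromov and H. Moscovici, \emph{Conjecture de
Novikov et fibr\'es presque plats}, C. R. Acad. Sci. Paris S\'er. I
\textbf{310} (1990), 273--277.

\bibitem[De]{De} P. Deligne, \emph{\'Equations diff\'erentielles \`a points
singuliers r\'eguliers}, Lecture Notes in Math. \textbf{163}, Springer, 1970.

\bibitem[DHZ]{DHZ} J. Dupont, R. Hain and S. Zucker, \emph{Regulators and
characteristic classes of flat bundles}, CRM Proc. Lecture Notes \textbf{24},
Amer. Math. Soc., 2000, 47--92; arXiv:alg-geom/9202023.

\bibitem[IS1]{IS1} J. N. Iyer and C. Simpson, \emph{Regulators of canonical
extensions are torsion: the smooth divisor case}, arXiv:0707.0372.

\bibitem[IS2]{IS2} J. N. Iyer and C. Simpson, \emph{Regulators of canonical
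extensions are torsion: the case of two transversally intersecting smooth
divisors}, arXiv:2608.11856.

\bibitem[IS3]{IS3} J. N. Iyer and C. Simpson, \emph{Torsion of extended
Chern--Simons classes for canonical extensions of flat bundles},
arXiv:2608.20877.

\bibitem[JZ]{JZ} J. Jost and K. Zuo, \emph{Harmonic maps of infinite energy
and rigidity results for representations of fundamental groups of
quasiprojective varieties}, J. Differential Geom. \textbf{47} (1997),
469--503.

\bibitem[MM]{MM} J. Milnor and J. Moore, \emph{On the structure of Hopf
algebras}, Ann. of Math. (2) \textbf{81} (1965), 211--264.

\bibitem[Mo1]{Mo} T. Mochizuki, \emph{A characterization of semisimple local
system by tame pure imaginary pluri--harmonic metric}, arXiv:math/0402122;
incorporated in Mem. Amer. Math. Soc. \textbf{185} (2007), no.~870.

\bibitem[Mo2]{Mo2} T. Mochizuki, \emph{Kobayashi--Hitchin correspondence for
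tame harmonic bundles and an application}, Ast\'erisque \textbf{309} (2006).

\bibitem[NS]{NS} Yu. P. Nesterenko and A. A. Suslin, \emph{Homology of the
general linear group over a local ring, and Milnor's $K$--theory}, Math.
USSR--Izv. \textbf{34} (1990), 121--145.

\bibitem[Qu]{Qu} D. Quillen, \emph{Characteristic classes of representations},
Lecture Notes in Math. \textbf{551}, Springer, 1976, 189--216.

\bibitem[Re]{Re} A. Reznikov, \emph{All regulators of flat bundles are
torsion}, Ann. of Math. (2) \textbf{141} (1995), 373--386.

\bibitem[Si1]{Si1} C. Simpson, \emph{Harmonic bundles on noncompact curves},
J. Amer. Math. Soc. \textbf{3} (1990), 713--770.

\bibitem[Si2]{Si2} C. Simpson, \emph{Higgs bundles and local systems}, Publ.
Math. IH\'ES \textbf{75} (1992), 5--95.

\bibitem[Su]{Su} A. A. Suslin, \emph{On the equivalence of $K$--theories},
Comm. Algebra \textbf{9} (1981), 1559--1566.

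\end{thebibliography}

\end{document}
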